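\documentclass[11pt]{amsart}

\usepackage{amssymb,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{lem}{section}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The finite-gap ansatz for the Toda lattice]{The finite-gap ansatz holds almost everywhere in the continuum limit of the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the continuum limit of the Toda lattice after the formation of shocks, for initial data which need not be analytic. Using an obstacle problem in the spectral plane, we prove that at every time the finite-gap ansatz holds at almost every point, and that on the microscopic scale the lattice converges in measure to the corresponding torus of finite-gap solutions.
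\end{abstract}

\maketitle

\section{Introduction and statement of results}

A Toda chain of $N$ particles with free ends is governed, in Flaschka's variables, by
\begin{equation}\label{e.toda}
\dot a_n=2(b_n^2-b_{n-1}^2),\qquad \dot b_n=b_n(a_{n+1}-a_n),\qquad b_0=b_N=0 .
\end{equation}
The Jacobi matrix $L(\tau)$ with diagonal $a_1,\dots,a_N$ and off-diagonal $b_1,\dots,b_{N-1}$ keeps its spectrum as the time $\tau$ varies. In the \emph{continuum limit} one takes slowly varying data
\[
a_n(0)=\bar a(n/N),\qquad b_n(0)=\bar b(n/N),
\]
and looks at the site $n\approx Nx$ at time $\tau=Nt$. Formally one obtains the hyperbolic system $\partial_ta=2\partial_x(b^2)$, $\partial_tb=b\,\partial_xa$, whose solutions in general break in finite time. The lattice then develops oscillations on the scale of a single site. Whitham's theory predicts that these are quasi-periodic waves with finitely many phases, modulated on the scale $N$; see~\cite{FFM,BK}, and~\cite{VDO} for a rigorous treatment of step data.

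Deift and McLaughlin~\cite{DM} computed the weak limit for all time, following the method of Lax and Levermore~\cite{LL}. To describe their result, set $\alpha:=\bar a-2\bar b$, $\beta:=\bar a+2\bar b$ and
\[
\cR:=\{(y,\lambda)\,:\,0\le y\le1,\ \alpha(y)\le\lambda\le\beta(y)\}.
\]
Write $\mu_E$ for the equilibrium measure of a compact set $E\subseteq\R$, and $G_y$ for the Green function of $\C\setminus[\alpha(y),\beta(y)]$ with pole at infinity. For $y\in[0,1]$ let
\begin{equation}\label{e.W}
\nu^0_y:=\int_0^y\mu_{[\alpha(s),\beta(s)]}\,ds,\qquad W_y:=\int_0^yG_s\,ds,\qquad\bar\nu:=\nu^0_1 .
\end{equation}
The data of~\cite{DM} are \emph{one-humped}, meaning that each nonempty set $\{y:(y,\lambda)\in\cR\}$ is an interval. On this interval $W_y(\lambda)$ has a constant value $V(\lambda)$. The weak limit at $(x,t)$ is expressed through the solution of
\begin{equation}\label{e.DM}
\min\left\{-\iint\log|\lambda-\lambda'|\,d\nu\,d\nu+2\int(V(\lambda)-t\lambda)\,d\nu\ :\ 0\le\nu\le\bar\nu,\ \nu(\R)=x\right\}.
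\end{equation}

The link with Whitham's theory rests on an assumption, the \emph{finite-gap ansatz}: the set on which neither constraint in~\eqref{e.DM} is active should be a finite union of intervals. Kuijlaars~\cite{Ku} proved the ansatz for real analytic spectral data, extending~\cite{DKM}. Theta-function asymptotics for the lattice were obtained in~\cite{BKMM}, again for analytic spectral data and under nondegeneracy conditions. In the other direction, Kuijlaars and McLaughlin~\cite{KM2} constructed $C^\infty$ initial data which generate infinitely many gaps at a later time. As far as we know, it has remained open whether for non-analytic data such failures are exceptional, and whether the oscillations after breaking are finite-gap waves at all.

We answer both questions, for data with any number of humps. We assume the following.
\begin{itemize}
\item[(H)] The functions $\bar a,\bar b$ are continuous on $[0,1]$, and $\bar b(y)\ge c\,y^k(1-y)^k$ for some $c,k>0$. There is a closed countable set $\Sigma\subseteq[0,1]$ containing $0$ and $1$ such that, on each component of $[0,1]\setminus\Sigma$, each of $\alpha$ and $\beta$ is $C^2$ and is either constant or without critical points.
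\end{itemize}
The last condition holds if $\alpha,\beta$ are $C^2$ in $(0,1)$ with isolated critical points. In particular it holds for generic smooth data and for analytic data.

Let $n(x):=\max\{1,\lceil Nx\rceil\}$, and let $\nu^N_{x,t}$ be $1/N$ times the counting measure of the eigenvalues of the upper left block of $L(Nt)$ of size $n(x)-1$. We put $U^\nu(z):=\int\log|z-\lambda|\,d\nu(\lambda)$, so that $\Delta U^\nu=2\pi\nu$. If $E$ is a finite union of intervals, $j_E$ denotes the signed measure on $E$, of zero mass and finite energy, for which $\lambda+U^{j_E}(\lambda)$ is constant on $E$.

\begin{thm}\label{T1}
Assume \emph{(H)}. For all $x\in[0,1]$ and $t\in\R$, the measures $\nu^N_{x,t}$ have a weak limit $\nu_{x,t}$, with the following properties.
\begin{enumerate}
\item[(i)] For every $t$ and almost every $x$,
\[
\partial_x\nu_{x,t}=\mu_{E(x,t)},
\]
where $E(x,t)$ is a finite union of nondegenerate compact intervals. For every $t$, the number of these intervals is a locally integrable function of $x$ outside a closed countable set.
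\item[(ii)] The Whitham equations hold in conservation form: $\partial_t\mu_{E(x,t)}=\partial_xj_{E(x,t)}$ in the sense of distributions.
\item[(iii)] If the data are one-humped, then $\nu_{x,t}$ solves~\eqref{e.DM}. For every $t$ and almost every $x$, the set $\{0<d\nu_{x,t}/d\bar\nu<1\}$ coincides with $E(x,t)$ up to a null set. Thus the finite-gap ansatz holds.
\end{enumerate}
\end{thm}

The second theorem describes the oscillations. Let $\Lambda:=\max|\bar a|+2\max\bar b$, so that $\|L(\tau)\|\le\Lambda$. Let $\cJ$ be the set of two-sided Jacobi matrices of norm at most $\Lambda$ with nonnegative off-diagonal entries. It is compact for the metric $d(J,J'):=\sum_k2^{-|k|}(|a_k-a_k'|+|b_k-b_k'|)$. Define $J_N(x,t)\in\cJ$ by extending $L(Nt)$ by zeros and shifting the site $n(x)$ to the origin.

For a finite union of intervals $E$, let $\cT(E)$ be the set of $J$ with positive off-diagonal entries and spectrum $E$ which are \emph{reflectionless}: every diagonal entry of $(J-\lambda-i0)^{-1}$ is purely imaginary for almost every $\lambda\in E$. If $E$ has $g+1$ components, then $\cT(E)$ is a $g$-dimensional torus depending continuously on the endpoints of $E$. It is invariant under the Toda flow, and its orbits are the classical theta-function solutions~\cite[Chapters 8, 9 and 13]{Te}.

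\begin{thm}\label{T2}
Assume \emph{(H)}. For every $t\in\R$,
\[
\lim_{N\to\infty}\int_0^1d\big(J_N(x,t),\cT(E(x,t))\big)\,dx=0 .
\]
\end{thm}

The Toda flow is continuous on $\cJ$. So, on windows of bounded size in space and time around all but $o(N)$ of the sites, the lattice is close to an exact finite-gap solution with spectrum $E(x,t)$. We do not determine the phase of this solution or a rate of convergence. In view of~\cite{KM2}, an exceptional set of $x$ has to be allowed in Theorem~\ref{T1}. For one-humped data the existence of the limit is the result of~\cite{DM}; we derive it again because we need the form that it takes.

The proofs treat the potential of $\nu_{x,t}$ as the solution of a thin obstacle problem and proceed by comparison. This way of handling a constrained logarithmic energy is used in~\cite{ASZ} for the Ginibre ensemble. Here the obstacle problem comes directly from the subharmonicity of the logarithm of a transfer matrix, an idea familiar from~\cite{CS}, and it resembles Kruzhkov's entropy inequalities~\cite{Kr}. The solutions increase with $x$, and we show that their free boundaries lie on Lipschitz graphs over the spectral axis. Monotone families were used to prove generic regularity in~\cite{Mo,FR}, and in~\cite{CF} for equilibrium measures without an upper constraint; see~\cite{KM1} for analytic fields. The critical values of $\alpha$ and $\beta$, where the obstacles are singular, require a two-phase argument in the spirit of~\cite{ACF}. Theorem~\ref{T2} then follows by the method of Kotani~\cite{Ko} and Simon~\cite{Si}.

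\section{The proofs}

Throughout, $z=\lambda+i\delta$, and $B_r(\lambda)$ is the disc in $\C$ of radius $r$ about the real point $\lambda$. ``Near $\lambda$'' means in such a disc. We extend~\eqref{e.W} to all $y\in\R$ by
\[
W_y:=y,\ \ \nu_y^0:=0\quad\text{for }y<0,\qquad W_y:=W_1+y-1,\ \ \nu^0_y:=\bar\nu\quad\text{for }y>1 .
\]
Since $0\le G_s(z)\le\log((|z|+\Lambda)/\bar b(s))$, the function $W_y(z)$ is continuous in $(y,z)$. We have $\Delta W_y=2\pi\nu^0_y$. For $y_1<y_2$ and an interval $I$,
\begin{equation}\label{e.rect}
\begin{aligned}
[y_1,y_2]\times I\subseteq\cR\quad&\Longrightarrow\quad W_{y_1}=W_{y_2}\ \text{ on }I,\\
([y_1,y_2]\times I)\cap\cR=\varnothing\quad&\Longrightarrow\quad\nu^0_{y_1}=\nu^0_{y_2}\ \text{ and }\ W_{y_1}<W_{y_2}\ \text{ on }I .
\end{aligned}
\end{equation}

\subsection{Formulation as an obstacle problem}

Consider the linear system
\begin{equation}\label{e.lax}
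\Psi_{n+1}=T_n\Psi_n,\quad\dot\Psi_n=Q_n\Psi_n,\qquad
T_n:=\frac1{b_n}\begin{pmatrix}0&1\\-b_n^2&z-a_{n+1}\end{pmatrix},\quad
Q_n:=\begin{pmatrix}a_n-z&2\\-2b_n^2&z-a_n\end{pmatrix}
\end{equation}
on the sites $1,\dots,N$. A multiplication shows that~\eqref{e.toda} implies $\dot T_n=Q_{n+1}T_n-T_nQ_n$, so the system is compatible. Its propagator between any two points $(n,\tau)$ is entire in $z$ and has determinant one. For $\Psi_n=\psi_n(1,r_n)^{\mathsf T}$ it reads
\begin{equation}\label{e.ric}
\begin{aligned}
\psi_{n+1}&=r_n\psi_n/b_n,&r_{n+1}&=z-a_{n+1}-b_n^2/r_n,\\
\dot\psi_n&=(a_n-z+2r_n)\psi_n,&\dot r_n&=-2b_n^2+2(z-a_n)r_n-2r_n^2 .
\end{aligned}
\end{equation}
Each of the conditions $r_1=z-a_1$ and $r_N=0$ is preserved in time. From now on $\Psi$ is the solution with $r_1=z-a_1$ and $\psi_1(0)=1$, and $\tilde\Psi$ is the one with $\tilde r_N=0$ and $\tilde\psi_N(0)=1$. By induction on $n$, for $z$ in a bounded set with $\delta>0$,
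\begin{equation}\label{e.r}
\Im r_n\ge\delta,\qquad\Im\tilde r_n\le0,\qquad|r_n|+|\tilde r_n|\le C/\delta ,
\end{equation}
uniformly in $n$, $\tau$ and $N$. Moreover $r_1\cdots r_n$ is the characteristic polynomial of the upper left $n\times n$ block of $L$. Hence, with $n=n(x)$,
\[
w^N_{x,t}(z):=\frac1N\log|\psi_n(Nt)|=t\Re z+U^{\nu^N_{x,t}}(z)-h_N(x,t),
\]
where
\begin{equation}\label{e.h}
Nh_N(x,t):=\int_0^{Nt}a_1\,d\tau+\sum_{k<n}\log b_k(Nt)=\int_0^{Nt}a_n\,d\tau+\sum_{k<n}\log b_k(0).
\end{equation}

The functions $h_N$ are locally bounded and uniformly Lipschitz in $t$, and $h_N-n(x)N^{-1}\log\Lambda$ is nonincreasing in $x$. For $|z|\ge2\Lambda$ we have $|r_n|\le C|z|$, so~\eqref{e.ric} gives
\begin{equation}\label{e.time}
|\partial_tw^N_{x,t}(z)|\le C|z|\qquad\text{for }|z|\ge2\Lambda .
\end{equation}
Since $L$ is tridiagonal, every polynomial $f$ satisfies
\begin{equation}\label{e.mom}
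\int f\,d\nu^N_{x,t}=\int_0^xf(J_N(\xi,t))_{00}\,d\xi+O(1/N).
\end{equation}
By Helly's theorem and these equicontinuity properties, any sequence of values of $N$ has a subsequence along which $h_N(x,t)\to h(x,t)$ and $\nu^N_{x,t}\rightharpoonup\nu_{x,t}$ for all $(x,t)$. We fix such a subsequence. Then $w^N_{x,t}$ converges, in $L^1_{\rm loc}(\C)$ and pointwise off $\R$, to
\[
w_{x,t}:=t\Re z+U^{\nu_{x,t}}-h(x,t).
\]

\begin{lem}\label{l.obst}
The limits have the following properties.
\begin{enumerate}
\item[(a)] We have $\nu_{x,t}(\R)=x$ and $0\le\nu_{x,t}\le\nu_{x',t}\le\bar\nu$ for $x\le x'$. Each $w_{x,t}$ is continuous on $\C$, and $w_{y,0}=W_y$ for $y\in[0,1]$.
\item[(b)] On each bounded set there is $c>0$ such that, for $x<x'$ and $y<y'$,
\[
w_{x',t}-w_{x,t}\ge c(x'-x)|\Im z|,\qquad W_{y'}-W_y\ge c(y'-y)|\Im z| .
\]
\item[(c)] The functions $|w_{x,t}-w_{x',t'}|$ and $|w_{x,t}-W_y|$, $y\in\R$, are subharmonic in $\C$.
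\item[(d)] We have $|w_{x,t'}-w_{x,t}|\le C(1+|z|)|t'-t|$. If $h(\cdot,t)$ is continuous at $x$, which is so for all but countably many $x$, then $w_{x',t}\to w_{x,t}$ locally uniformly as $x'\to x$.
\item[(e)] The measure $\nu_{x,t}$ does not depend on the subsequence.
\end{enumerate}
\end{lem}

We use (c) mostly in the following form. On any open subset of $\C$,
\begin{equation}\label{e.obst}
w_{x,t}\ge W_y\ \Longrightarrow\ \nu_{x,t}\ge\nu^0_y,\qquad\qquad w_{x,t}\le W_y\ \Longrightarrow\ \nu_{x,t}\le\nu^0_y .
\end{equation}
In view of~\eqref{e.rect}, this is a thin obstacle problem, with one obstacle over $\lambda$ for each component of $\{y:(y,\lambda)\in\cR\}$.

\begin{proof}
(a) The right side of~\eqref{e.mom} is the integral of $f$ against a positive measure which increases with $x$. For $x=1$ it does not depend on $t$. At $t=0$, the matrix $J_N(\xi,0)$ tends to the constant Jacobi matrix with spectrum $[\alpha(\xi),\beta(\xi)]$, so $\nu_{y,0}=\nu^0_y$, as in~\cite{KV}. Also $h(y,0)=\int_0^y\log\bar b$ by (H). The interval $[\alpha(s),\beta(s)]$ has capacity $\bar b(s)$, so $w_{y,0}=W_y$. Finally, $U^{\nu_{x,t}}$ and $U^{\bar\nu-\nu_{x,t}}$ are upper semicontinuous and their sum is continuous. Hence both are continuous.

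(b) Let $\delta>0$ and $F_n:=|\psi_n|^2\Im r_n=\Im(b_n\bar\psi_n\psi_{n+1})$. By~\eqref{e.ric}, $F_n-F_{n-1}=\delta|\psi_n|^2$. Thus
\[
F_{n+1}-F_{n-1}\ge2\delta|\psi_n\psi_{n+1}|\ge2\delta F_n/\Lambda\ge2\delta F_{n-1}/\Lambda .
\]
With~\eqref{e.r} this gives $w_{x',t}-w_{x,t}\ge\frac14(x'-x)\log(1+2\delta/\Lambda)$. The claim for $W_y$ follows from the case $t=0$ and the definition of $W_y$ outside $[0,1]$.

(c) Let $M(z)$ be the propagator of~\eqref{e.lax} from $p'=(n(x'),Nt')$ to $p=(n(x),Nt)$. For $\delta>0$,
\[
M=S(p)\begin{pmatrix}\psi(p)/\psi(p')&0\\0&\tilde\psi(p)/\tilde\psi(p')\end{pmatrix}S(p')^{-1},\qquad S:=\begin{pmatrix}1&1\\r&\tilde r\end{pmatrix}.
\]
By~\eqref{e.r}, $\|S^{\pm1}\|\le C\delta^{-2}$ on bounded sets. As $\det M=1$, the product of the two diagonal entries is $\det S(p')/\det S(p)$. Therefore
\[
\frac1N\log\|M(z)\|=\big|w^N_{x,t}(z)-w^N_{x',t'}(z)\big|+O\Big(\frac{1+|\log|\delta||}N\Big),
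\]
and by conjugation the same holds for $\delta<0$. The left side is subharmonic because $M$ is entire. Passing to the limit in $L^1_{\rm loc}$ proves the first claim, and hence the second for $y\in[0,1]$.

If $y<0$, then $w_{x,t}-W_y$ is subharmonic everywhere. Where it is negative we have $w_{x,t}<W_0$, so $\nu_{x,t}=0$ and it is harmonic. Thus its modulus is subharmonic. The case $y>1$ is symmetric.

(d) The first claim follows from~\eqref{e.time}, (c) and the maximum principle. For the second, $|\nu_{x',t}-\nu_{x,t}|\le\bar\nu$ has mass $|x'-x|$, and $\log|z-\cdot|$ is $\bar\nu$-integrable for every $z$. So $w_{x',t}\to w_{x,t}$ pointwise, and (b) and Dini's theorem apply.

(e) Let $w,w'$ be two subsequential limits at $(x,t)$, with measures $\nu,\nu'$. If $w(\lambda)>w'(\lambda)$, choose $y$ with $w(\lambda)>W_y(\lambda)>w'(\lambda)$. By~\eqref{e.obst}, $\nu\ge\nu^0_y\ge\nu'$ near $\lambda$. The same argument applies with the roles exchanged, so $|w-w'|$ is subharmonic. It is bounded because $\nu$ and $\nu'$ have the same mass. By Liouville's theorem $w-w'$ is constant, and so $\nu=\nu'$.
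\end{proof}

\subsection{Locating the solution among the obstacles}

We need two local lemmas. The first is a version of a standard barrier argument, cf.~\cite{Ca}.

\begin{lem}\label{l.bar}
Let $v$ be continuous in $B_r(\lambda_0)$, harmonic off $\R$, and superharmonic near each real point at which $v<0$. If $v\ge c(|\Im z|-r/16)$ in $B_r(\lambda_0)$ for some $c>0$, then $v\ge0$ in $B_{r/2}(\lambda_0)$.
\end{lem}

\begin{proof}
We may take $\lambda_0=0$ and $r=c=1$. For real $|\lambda_1|\le\frac12$, let $q:=\frac12|\delta|+\delta^2-(\lambda-\lambda_1)^2$. On the boundary of the square $\{|\lambda-\lambda_1|\le\frac14,\ |\delta|\le\frac14\}$ we have $q\le|\delta|-\frac1{16}\le v$. The function $q$ is subharmonic, harmonic off $\R$, and nonpositive on $\R$. So $v-q$ is superharmonic where it is negative, and hence $v\ge q$ in the square. In particular $v(\lambda_1+i\delta)\ge0$ for $|\delta|\le\frac14$. For larger $|\delta|$ this is part of the hypothesis.
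\end{proof}

Call $u$ \emph{admissible} if it is continuous, even in $\Im z$ and harmonic off $\R$, and $|u|$ is subharmonic. Then $u^+$ and $u^-$ are subharmonic. The functions $\pm(w_{x,t}-W_y)$ are admissible.

\begin{lem}\label{l.two}
Let $u_0,u_1,u_2,u_3$ be admissible near $\lambda_0$, with $u_{i+1}-u_i\ge c|\Im z|$ for some $c>0$. Then $u_0\le0$ near $\lambda_0$, or $u_3\ge0$ near $\lambda_0$.
\end{lem}

\begin{proof}
Take $\lambda_0=0$ and write $M_f(r):=\max_{|z|\le r}f$. We use the Carleman--Tsuji estimate~\cite[Theorem III.67]{Ts}. Let $f\ge0$ be continuous and subharmonic for $|z|\le R$, and suppose that it has a zero on every circle $|z|=s\le R$. If $\theta_f(s)$ is the angular measure of $\{f>0\}$ on that circle, then
\begin{equation}\label{e.tsuji}
M_f(r)\le C\,M_f(R)\exp\Big(-\int_{2r}^{R/2}\frac{\pi\,ds}{s\,\theta_f(s)}\Big),\qquad0<r<R/4 .
\end{equation}

Suppose that both alternatives fail. Lemma~\ref{l.bar}, applied to $-u_0$ and to $u_3$, shows that
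\begin{equation}\label{e.lin}
M_f(r)\ge cr/16\qquad\text{for all small }r
\end{equation}
when $f=u_1^+$ and when $f=u_2^-$. Since $u_1\le u_2$, the same holds for $u_2^+$ and $u_1^-$. By the maximum principle, each of these four functions is positive somewhere on every small circle.

If two of them, $f$ and $g$, have disjoint positivity sets, then $\theta_f+\theta_g\le2\pi$, and so $\pi/\theta_f+\pi/\theta_g\ge2$. By~\eqref{e.tsuji}, $M_f(r)M_g(r)\le Cr^2$. Applying this to $u_1^\pm$ and to $u_2^\pm$, and using~\eqref{e.lin}, we get $|u_1|+|u_2|\le C|z|$. Hence $\nabla u_1$ and $\nabla u_2$ are bounded in $\{\Im z\ge|z|/4\}$ near $0$.

Now take $f=u_1^+$ and $g=u_2^-$, whose positivity sets are also disjoint. Let $A$ be the arc $\{|z|=s,\ \Im z\ge s/2\}$. If $f$ or $g$ vanishes on $A$, then its angle is at most $2\pi/3$, and $\pi/\theta_f+\pi/\theta_g\ge9/4$. Otherwise $u_1+u_2$ changes sign on $A$. At one of its zeros, $u_2=-u_1\ge cs/4$. By the gradient bound, $u_1<0<u_2$ on an arc of angle $\eta>0$ independent of $s$, so that $\theta_f+\theta_g\le2\pi-\eta$.

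In both cases $\pi/\theta_f+\pi/\theta_g\ge2+\eta'$ with $\eta'>0$ independent of $s$. Then~\eqref{e.tsuji} gives $M_f(r)M_g(r)\le Cr^{2+\eta'}$, contradicting~\eqref{e.lin}.
\end{proof}

We now fix $t$ and write $w_x=w_{x,t}$, $\nu_x=\nu_{x,t}$ and $h(x)=h(x,t)$. The next lemma attaches to each $(x,\lambda)$ a position $Y$ in the initial data.

\begin{lem}\label{l.Y}
For each $x\in[0,1]$ and $\lambda\in\R$ there is a unique $Y(x,\lambda)\in\R$ such that, whenever $y_1<Y(x,\lambda)<y_2$,
\begin{equation}\label{e.sand}
W_{y_1}\le w_x\le W_{y_2}\qquad\text{near }\lambda .
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] There is a fixed disc about $\lambda$ in which~\eqref{e.sand} remains true for $w_{x,t'}$, with $t'$ close to $t$. If $h$ is continuous at $x$, the same holds for $w_{x'}$, with $x'$ close to $x$.
\item[(b)] The function $Y$ is continuous in $\lambda$ and strictly increasing in $x$.
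\end{enumerate}
\end{lem}

\begin{proof}
The set of $y$ for which $w_x\ge W_y$ near $\lambda$ is a half-line unbounded below. The set of $y$ for which $w_x\le W_y$ near $\lambda$ is a half-line unbounded above. By Lemma~\ref{l.obst}(b) they share at most one point. Given $y<y'$, apply Lemma~\ref{l.two} to the functions $w_x-W_{y''}$, for four values $y''$ decreasing from $y'$ to $y$. It shows that $y'$ is in the second set or $y$ is in the first. So the two half-lines have the same endpoint, which is $Y(x,\lambda)$. Continuity in $\lambda$ is immediate from~\eqref{e.sand}.

For (a), use~\eqref{e.sand} with a value between $y_1$ and $Y(x,\lambda)$. This gives $w_x-W_{y_1}\ge c|\Im z|$ in some disc $B_r(\lambda)$. By Lemmas~\ref{l.obst}(d) and~\ref{l.bar}, the nearby functions lie above $W_{y_1}$ in $B_{r/2}(\lambda)$. The upper bound is proved in the same way.

Clearly $Y$ is nondecreasing in $x$. Suppose that $Y(x,\lambda)=Y(x',\lambda)=y$ with $x<x'$. Apply Lemma~\ref{l.two} to $w_{x_i}-W_y$, where $x<x_0<\dots<x_3<x'$. If $w_{x_3}\ge W_y$ near $\lambda$, then $w_{x'}-W_y\ge c|\Im z|$ there. By Lemma~\ref{l.bar}, $w_{x'}\ge W_{y+\ep}$ near $\lambda$ for small $\ep>0$, which contradicts $Y(x',\lambda)=y$. If instead $w_{x_0}\le W_y$ near $\lambda$, we contradict $Y(x,\lambda)=y$ in the same way.
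\end{proof}

Define
\[
O(x):=\{\lambda:(Y(x,\lambda),\lambda)\in\operatorname{int}\cR\},\qquad Z(x):=\{\lambda:(Y(x,\lambda),\lambda)\in\partial\cR\}.
\]
The set $O(x)$ is open, $Z(x)$ is compact, and $\partial O(x)\subseteq Z(x)$. Suppose that $h$ is continuous at $x$. Combining Lemma~\ref{l.Y}(a) with~\eqref{e.rect} and~\eqref{e.obst}, we find that for $x'$ close to $x$,
\begin{equation}\label{e.const}
\begin{aligned}
w_{x'}&=w_x&&\text{on a fixed real neighborhood of any given }\lambda\in O(x),\\
\nu_{x'}&=\nu_x&&\text{on a fixed neighborhood of any given }\lambda\notin O(x)\cup Z(x).
\end{aligned}
\end{equation}
The same is true of $w_{x,t'}$ and $\nu_{x,t'}$ for $t'$ close to $t$.

The main step is to count the points of $Z(x)$.

\begin{lem}\label{l.count}
Every $x_0\in(0,1)$ outside a countable set has a neighborhood on which $\#Z(x)$ is bounded by an integrable function.
\end{lem}

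\begin{proof}
Call a point of $\partial\cR$ \emph{singular} if it is $(y,\alpha(y))$ or $(y,\beta(y))$ with $y\in\Sigma$. By Lemma~\ref{l.Y}(b), each singular point is of the form $(Y(x,\lambda),\lambda)$ for at most one $x$. We discard these values of $x$, and the discontinuities of $h$. Let $x_0$ be any other point.

By compactness of $[-\Lambda,\Lambda]$, it suffices to find for each $\lambda_0$ an open interval $I\ni\lambda_0$ such that $\#(Z(x)\cap I)$ has an integrable bound near $x_0$. Put $y_0:=Y(x_0,\lambda_0)$. By Lemma~\ref{l.Y}(a), $Y$ is continuous at $(x_0,\lambda_0)$. So the claim is trivial if $(y_0,\lambda_0)\notin\partial\cR$. It is also trivial if $\partial\cR$ coincides with the line $\lambda=\lambda_0$ near this point.

In the remaining cases $\partial\cR$ is locally a $C^2$ graph $y=\gamma(\lambda)$. Here $\gamma$ is a local inverse of $\alpha$ or $\beta$, or $\gamma\equiv0$, or $\gamma\equiv1$. We treat the case in which $\cR$ is locally $\{y\le\gamma(\lambda)\}$. The other case is the same, with $W_{y_2}-w_x$ in place of $u_x$ below and the direction of $x$ reversed.

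Fix $y_1<y_0<y_2$ close to $y_0$. Then choose $r>0$ and an interval $X$ about $x_0$ such that $y_1<\gamma<y_2$ on $(\lambda_0-4r,\lambda_0+4r)$, and $W_{y_1}\le w_x\le W_{y_2}$ in $B_{4r}(\lambda_0)$ for $x\in X$. On this real interval, $\nu^0_{y_2}-\nu^0_{y_1}$ has the density
\[
\sigma(\lambda)=\frac1\pi\int_{y_1}^{\gamma(\lambda)}\frac{dy}{\sqrt{(\lambda-\alpha(y))(\beta(y)-\lambda)}} .
\]
This function is Lipschitz. Indeed, if $\gamma$ is constant, the integrand is smooth in $\lambda$. If $\gamma$ inverts $\alpha$, substitute $y=y_1+s(\gamma(\lambda)-y_1)$. Then $\lambda-\alpha(y)$ is $1-s$ times a positive $C^1$ function of $(s,\lambda)$. The case of $\beta$ is identical.

Let $u_x:=w_x-W_{y_1}$. We claim that in $B_{4r}(\lambda_0)$,
\begin{equation}\label{e.sig}
u_x\ge0,\qquad0\le\Delta u_x\le2\pi\sigma\,d\lambda,\qquad\Delta u_x=2\pi\sigma\,d\lambda\ \text{ on }\{u_x>0\}.
\end{equation}
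The inequalities follow from~\eqref{e.obst}. If $u_x(\lambda)>0$, then $w_x(\lambda)>W_{y_1}(\lambda)=W_{\gamma(\lambda)}(\lambda)$. So $w_x>W_y$ near $\lambda$ for some $y\in(\gamma(\lambda),y_2)$, and therefore $\nu_x\ge\nu^0_y=\nu^0_{y_2}$ near $\lambda$. This proves~\eqref{e.sig}. By~\eqref{e.rect} and~\eqref{e.sand} we also have
\begin{equation}\label{e.side}
Y(x,\lambda)>\gamma(\lambda)\ \Longrightarrow\ u_x(\lambda)>0,\qquad Y(x,\lambda)<\gamma(\lambda)\ \Longrightarrow\ u_x(\lambda)=0 .
\end{equation}

Next, the functions $u_x$, $x\in X$, are uniformly Lipschitz in $B_{2r}(\lambda_0)$. To see this, let $\lambda_1$ be a real zero of $u_x$. By~\eqref{e.sig} and Jensen's formula, the mean of $u_x$ on $\partial B_\rho(\lambda_1)$ is at most $C\rho$. As $u_x$ is nonnegative and subharmonic, $u_x\le C\rho$ in $B_{\rho/2}(\lambda_1)$. Given a non-real $z\in B_{2r}(\lambda_0)$, let $\rho$ be the minimum of $r/4$ and the distance from $z$ to the real zeros of $u_x$. Then $0\le u_x\le C\rho$ in the disc of radius $\rho$ about $z$. Extend $\sigma$ to a compactly supported Lipschitz function, whose potential $U^\sigma$ is Lipschitz in $\C$. In that disc $u_x-U^\sigma$ is harmonic, with oscillation at most $C\rho$. So $|\nabla u_x(z)|\le C$.

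We now compare $u_x$ with a translate. For real $s$ with $0<|s|\le r$, and $x,\,x+K|s|\in X$, set
\[
v(z):=u_{x+K|s|}(z)-u_x(z+s)-C_1|s|\,|\Im z|\qquad\text{in }B_r(\lambda_0),
\]
where $C_1$ is $\pi$ times the Lipschitz constant of $\sigma$. If $v(\lambda)<0$, then $u_x(\lambda+s)>0$. So by~\eqref{e.sig}, near such a point,
\[
\Delta v\le\big(2\pi\sigma(\lambda)-2\pi\sigma(\lambda+s)-2C_1|s|\big)\,d\lambda\le0 .
\]
By Lemma~\ref{l.obst}(b) and the Lipschitz bound, $v\ge(cK-C_1)|s|\,|\Im z|-C|s|$. We fix $K$ large, independently of $x$ and $s$. Lemma~\ref{l.bar} then gives $v\ge0$ in $B_{r/2}(\lambda_0)$. On $I:=(\lambda_0-r/2,\lambda_0+r/2)$ this means that
\begin{equation}\label{e.slide}
u_{x+K|\lambda-\lambda'|}(\lambda')\ge u_x(\lambda)\qquad(\lambda,\lambda'\in I).
\end{equation}

Let $x,x'\in X$, $\lambda\in Z(x)\cap I$ and $\lambda'\in Z(x')\cap I$. Then $Y(x,\lambda)=\gamma(\lambda)$ and $Y(x',\lambda')=\gamma(\lambda')$. Suppose that $x'>x+K|\lambda-\lambda'|$, and pick $\xi>x$ with $\xi':=\xi+K|\lambda-\lambda'|<x'$. By Lemma~\ref{l.Y}(b) and~\eqref{e.side}, $u_\xi(\lambda)>0$ and $u_{\xi'}(\lambda')=0$. This contradicts~\eqref{e.slide}. Hence $|x-x'|\le K|\lambda-\lambda'|$.

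Thus $\{(x,\lambda)\in X\times I:\lambda\in Z(x)\}$ lies in the graph $x=f(\lambda)$ of a $K$-Lipschitz function on $I$. By Banach's indicatrix formula,
\[
\int_\R\#f^{-1}(x)\,dx=\int_I|f'|\,d\lambda\le K|I| .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

The convergence of $\nu^N_{x,t}$ follows from Lemma~\ref{l.obst}(e).

\emph{Proof of} (i). Fix $t$. The points having no neighborhood as in Lemma~\ref{l.count} form a closed countable set. For almost every $x$, the set $Z(x)$ is finite, $h$ is differentiable at $x$, and the weak derivative $\kappa:=\partial_x\nu_x$ exists and is a probability measure. Fix such an $x$ and put $E:=\overline{O(x)}$. This is a finite union of at most $\#Z(x)$ nondegenerate intervals.

As $x'\to x$, the quotients $(w_{x'}-w_x)/(x'-x)$ converge off $\R$ to
\begin{equation}\label{e.Gamma}
\Gamma:=U^\kappa-h'(x).
\end{equation}
They are nonnegative and locally uniformly bounded above. By~\eqref{e.const} they vanish on any given compact subset of $O(x)$ when $x'$ is close to $x$. By the reflection principle, $\Gamma$ extends from the upper half-plane across $O(x)$ to a harmonic function which is odd in $\delta$. In particular $U^\kappa=h'(x)$ on $O(x)$.

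Also by~\eqref{e.const}, $\kappa$ is carried by $O(x)\cup Z(x)$. It has no atoms, because $\Gamma\ge0$. So $\kappa$ is a probability measure on $E$ of finite energy, whose potential is constant on $E$ outside a finite set. Hence $\kappa=\mu_E$. In particular $E=E(x,t)$ is the support of $\partial_x\nu_{x,t}$, and it does not depend on the subsequence.

\emph{Proof of} (ii). Let $(x,t)$ be as above and let $D_{t'}:=(w_{x,t'}-w_{x,t})/(t'-t)$. By Lemma~\ref{l.obst}(d), these functions are locally uniformly bounded. Moreover $D_{t'}-\Re z$ is harmonic outside $[-\Lambda,\Lambda]$, including at infinity, so it is uniformly bounded on $\C$.

Consider any subsequential limit of $D_{t'}$ as $t'\to t$. By~\eqref{e.const} and reflection, it is harmonic outside $E\cup Z(x)$, it vanishes continuously on $O(x)$, and it differs from $\Re z$ by a bounded function. The finite set $Z(x)$ is negligible in the maximum principle for bounded functions. So these properties determine the limit, and it equals $\Re z+U^{j_E}$ plus a constant. Taking Laplacians gives $\partial_t\nu_{x,t}=j_{E(x,t)}$.

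For smooth $f$, the function $\int f\,d\nu_{x,t}$ is Lipschitz in $(x,t)$ by Lemma~\ref{l.obst}(a) and (d). Equality of its mixed distributional derivatives is (ii).

\emph{Proof of} (iii). Let the data be one-humped and let $\lambda\in[\min\alpha,\max\beta]$. If $w_{x,t}(\lambda)<V(\lambda)$, then $w_{x,t}<W_y$ near $\lambda$ for some $y$ to the left of $\{y:(y,\lambda)\in\cR\}$. By~\eqref{e.obst}, $\nu_{x,t}\le\nu^0_y=0$ near $\lambda$. Likewise, $\nu_{x,t}=\bar\nu$ near $\lambda$ if $w_{x,t}(\lambda)>V(\lambda)$. Therefore
\[
\int\big(V-t\lambda-U^{\nu_{x,t}}\big)\,d(\nu-\nu_{x,t})=\int(V-w_{x,t})\,d(\nu-\nu_{x,t})\ge0
\]
for every competitor $\nu$ in~\eqref{e.DM}. By strict convexity, $\nu_{x,t}$ is the minimizer.

Finally, by~\eqref{e.sand} and~\eqref{e.obst}, $\nu^0_{y_1}\le\nu_{x,t}\le\nu^0_{y_2}$ near $\lambda$, with $y_1,y_2$ as close to $Y(x,\lambda)$ as we wish. If $\lambda\in O(x)$, the densities of $\nu^0_{y_1}$ and $\bar\nu-\nu^0_{y_2}$ are positive near $\lambda$. If $\lambda\notin O(x)\cup Z(x)$, then near $\lambda$ the two bounds are both $0$ or both $\bar\nu$. Since $Z(x)$ is finite for almost every $x$, this proves (iii). \qed

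\subsection{Proof of Theorem~\ref{T2}}

Fix $t$. We regard the map sending $x$ to the Dirac mass at $J_N(x,t)$ as an element of the dual of $L^1((0,1);C(\cJ))$. Along a further subsequence it converges weakly-$*$ to a family $(P_x)$ of probability measures on $\cJ$. The function $(x,J)\mapsto d(J,\cT(E(x,t)))$ is an allowed test function. Since we may start from any sequence of values of $N$, it suffices to show that $P_x(\cT(E(x,t)))=1$ for almost every $x$.

The matrix $J_N(x+1/N,t)$ is the shift of $J_N(x,t)$, so $P_x$ is shift invariant for almost every $x$. Write $\E$ for the mean with respect to $P_x$. By~\eqref{e.mom}, the mean spectral measure at the site $0$ is $\kappa=\partial_x\nu_x=\mu_E$, where $E=E(x,t)$. By shift invariance, the spectrum of $J$ is almost surely contained in $E$. The function $\log b_0$ is upper semicontinuous and bounded above on $\cJ$, so the first formula in~\eqref{e.h} gives
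\begin{equation}\label{e.logb}
\E\log b_0\ge h'(x)>-\infty
\end{equation}
for almost every $x$. In particular all the $b_k$ are positive almost surely. We fix an $x$ with these properties and with those used in the proof of Theorem~\ref{T1}(i).

Let $\delta>0$ and $g:=((J-z)^{-1})_{00}$. Let $m_n^+$ and $m_n^-$ be the $(n,n)$ entries of the resolvents of the restrictions of $J$ to $[n,\infty)$ and $(-\infty,n]$. For fixed $z$, the quantities $|m_n^\pm|$ and $\Im m_n^\pm$ are bounded above and below by positive constants. We have the Thouless formula
\[
\E\log|m_0^\pm|=-U^\kappa(z).
\]
Indeed, $\det(z-J|_{[1,n]})$ is the product over $k\le n$ of the negative reciprocals of the $(k,k)$ entries of $(J|_{[1,k]}-z)^{-1}$. These entries differ from $m_k^-$ by $o(1)$ as $k\to\infty$, uniformly on $\cJ$, while $n^{-1}\E\log|\det(z-J|_{[1,n]})|\to U^\kappa(z)$. The case of $m^+$ is symmetric.

Put $p_n^+:=b_n^2\Im m_{n+1}^+$ and $p_n^-:=b_{n-1}^2\Im m_{n-1}^-$. The relation $-1/m_0^+=z-a_0+b_0^2m_1^+$ gives
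\[
p_{-1}^+=|b_{-1}m_0^+|^2(\delta+p_0^+),
\]
and there is a similar identity for $p^-$. We take logarithms, which are integrable by~\eqref{e.logb}, and use shift invariance. With $\Gamma$ as in~\eqref{e.Gamma}, we obtain
\[
\E\log(1+\delta/p_0^\pm)=2\big(U^\kappa(z)-\E\log b_0\big)\le2\Gamma(z).
\]
Now $\log(1+\delta/p)\ge\delta/(p+\delta/2)$, and $\delta+p_0^++p_0^-=\Im(-1/g)=\Im g/|g|^2$. Hence
\[
\frac{4\Gamma(z)}\delta\ge\E\Big[\frac1{p_0^++\delta/2}+\frac1{p_0^-+\delta/2}\Big]\ge4\,\E\frac{|g|^2}{\Im g}.
\]
Since $\E\Im g=\partial_\delta U^\kappa=\partial_\delta\Gamma$, it follows that
\[
\E\frac{(\Re g)^2}{\Im g}\le\frac{\Gamma(\lambda+i\delta)}\delta-\partial_\delta\Gamma(\lambda+i\delta).
\]

For $\lambda\in O(x)$ the right side tends to $0$ as $\delta\to0$, because $\Gamma$ has a smooth odd extension across $O(x)$. For each $J$, the boundary value $g(\lambda+i0)$ is finite and nonzero for almost every $\lambda$. By Fatou's lemma and Fubini's theorem, almost surely $\Re g(\lambda+i0)=0$ for almost every $\lambda\in E$. Then $\Im g(\lambda+i0)>0$ for almost every $\lambda\in E$, so the spectrum is all of $E$. By shift invariance the same conclusion holds at every site. Thus $J\in\cT(E)$ almost surely. \qed

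\section{An example: constant data}

We end with a case in which the bands can be written down. Take $\bar a=0$ and $\bar b=\frac12$. Then $\cR=[0,1]\times[-1,1]$, $V=0$ and $\bar\nu=\mu_{[-1,1]}$. The horizontal sides of $\cR$ produce band edges which stay at $\pm1$. The vertical sides produce moving edges, which describe two rarefaction waves entering from the free ends. These waves meet at $t=\frac12$.

\begin{prop}
For $0<t\le\frac12$,
\[
E(x,t)=\begin{cases}
[1-2x/t,\,1],&0<x<t,\\
[-1,1],&t<x<1-t,\\
[-1,\,-1+2(1-x)/t],&1-t<x<1 .
\end{cases}
\]
\end{prop}

\begin{proof}
By Theorem~\ref{T1}(iii), it is enough to solve~\eqref{e.DM}. For an interval $E$ with midpoint $m$ we have $j_E=(\lambda-m)\mu_E$. So $\nu:=x\mu_E+tj_E$ has mass $x$, and $t\lambda+U^\nu$ is constant on $E$.

If $t<x<1-t$ and $E=[-1,1]$, then $\nu=(x+t\lambda)\bar\nu$ satisfies both constraints strictly, so it is the minimizer. If $x<t$ and $E=[e,1]$ with $e=1-2x/t$, then
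\[
d\nu=\frac t\pi\sqrt{\frac{\lambda-e}{1-\lambda}}\,d\lambda\quad\text{on }(e,1),\qquad\frac{d\nu}{d\bar\nu}=t\sqrt{(\lambda-e)(1+\lambda)}\le2\sqrt{xt}<1 .
\]
For $\lambda<e$, the derivative of $t\lambda+U^\nu$ is $t\sqrt{(e-\lambda)/(1-\lambda)}>0$. So this function lies below its value on $E$ there, and $\nu$ is again the minimizer. The last case follows from the symmetry which replaces $x$ by $1-x$ and $d\nu(\lambda)$ by $d\bar\nu(\lambda)-d\nu(-\lambda)$.
\end{proof}

Here each torus is a single point. In the left wave, for example, Theorem~\ref{T2} says that $a_{n(x)}(Nt)\to1-x/t$ and $b_{n(x)}(Nt)\to x/(2t)$ in measure.

\end{document}
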